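\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,enumitem}
\usepackage[round]{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\KL}{D_{\mathrm{KL}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\rd}{\mathrm d}
\newcommand{\tO}{\widetilde O}
\newcommand{\ide}{\mathbf I}
\newcommand{\one}{\mathbf 1}

\title{On Log-Concave Sampling over Networks in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

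\begin{document}
\maketitle

\begin{abstract}
We study the cost of sampling from a distribution whose potential is $\sum_v h_v(x_v)+\frac12\sum_{uv}w_{uv}(x_u-x_v)^2$, where $w$ is an arbitrary weighted graph and the $h_v$ are arbitrary convex functions of one variable, given by evaluation oracles. They need not be smooth or strongly convex, and they may contain hard constraints. We show that a sample within total variation distance $\varepsilon$ can be drawn from a cold start in total time $m^{1+o(1)}$, where $m$ is the number of nodes and edges, whenever $1/\varepsilon$ and the numerical data are polynomially bounded. This is optimal up to the $o(1)$, and no condition number appears in the bound. The result extends to variables in $\R^d$ with additional smooth node terms and non-quadratic couplings, at the price of a factor $\kappa d^4$, where $\kappa$ is the largest condition number of a single smooth term. The algorithm is a hierarchy of Gibbs samplers, analyzed through a maximum principle.
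\end{abstract}

\section{Introduction}

Many of the large sampling problems in statistics and physics live on a network: there is a variable at each node, and variables interact along edges. When the distribution is Gaussian with a diagonally dominant precision matrix, the methods behind fast Laplacian solvers \citep{ST14} produce a sample in nearly linear time on every graph \citep{Cheng14}. For non-Gaussian log-concave models, the available running times contain a global condition number or an additional power of the number of nodes.

In this work we remove both. We consider the target
\begin{equation}\label{eq:target}
\pi(x)\propto\exp\Big(-\sum_{v\in\cV}\sum_{a=1}^d h_{v,a}(x_{v,a})-\sum_{v\in\cV}f_v(x_v)-\sum_{uv\in E}g_{uv}(x_u-x_v)\Big),\qquad x_v\in\R^d,
\end{equation}
on an arbitrary graph $(\cV,E)$ with $m=|\cV|+|E|$. The $h_{v,a}$ are arbitrary convex functions on intervals. Each $f_v$ and each $g_{uv}$ is either absent, or smooth and strongly convex with its own condition number at most $\kappa$. The scales of different terms are unrelated, so quadratic couplings $\frac12w_{uv}\|x_u-x_v\|_2^2$ have $\kappa=1$ whatever their weights. Our main result (Theorems \ref{thm:scalar} and \ref{thm:main}) is that for every $\delta>0$, a sample within total variation distance $\varepsilon$ of $\pi$ can be drawn with
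\begin{equation}\label{eq:cost}
C_\delta\,\kappa\,d^4\,m\,(\kappa dmU/\varepsilon)^{\delta}
\end{equation}
operations and evaluations of single terms. Here $U$ bounds the magnitude of the data. No warm start is needed. For fixed $d$ and $\kappa$ and polynomially bounded $U/\varepsilon$, the cost is $m^{1+o(1)}$, while reading the graph already takes time $m$.

The case $d=1$ with quadratic couplings contains the main difficulty and many applications. It includes box-truncated Gaussians whose precision is a Laplacian plus a nonnegative diagonal matrix, and the free field above a hard wall. It also includes the posterior of such a Gaussian field under any log-concave likelihood at the nodes, such as probit, logistic, Poisson, quantile or censored observations. These are standard latent Gaussian models \citep{RMC09}. To our knowledge, an almost-linear bound on general graphs was not known even for box constraints.

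\citet{Yuan23} analyzed the Gibbs sampler for \eqref{eq:target} on bipartite graphs, with strongly convex node terms and couplings $\sigma_{uv}\|x_u-x_v\|_2^2/(2\eta)$. Their work extends the analyses of the proximal sampler \citep{LST21,CCSW22} and of split Gibbs samplers \citep{VPD22}, and they asked about general graphs and about the limit $\eta\to0$. \citet{ALZ24} then proved sharp entropy contraction for the random-scan Gibbs sampler on every graph, allowing separable non-smooth terms. In these results the number of sweeps grows at least linearly with a global condition number. That number is of order $1/\eta$ for strong couplings, and of order $n^2$ on a path of $n$ nodes pinned at one end. The slowdown is real for these chains. The bound \eqref{eq:cost} shows that it is not a feature of the sampling problem.

General-purpose methods do not give \eqref{eq:cost} either. Without smoothness, their bounds involve at least $n^2$ evaluations of the whole potential in dimension $n$ \citep{LV06,KV26}. The composite sampler of \citet{LC26} uses a number of gradients of order $\sqrt n$ times the global condition number. For smooth potentials, \citet{OpenAI26} and \citet{Guo26} reduced the dependence of the query complexity on the dimension to $n^\delta$. When the terms $h_{v,a}$ are absent, one can combine those results with a Laplacian preconditioner to bound the number of queries. They do not apply to kinks and constraints, and they pay for node terms whose curvature varies widely.

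Our method is closest to two earlier ones. Multigrid Monte Carlo \citep{GS89} moves whole clusters of nodes by a common shift; \citet{KMS24} prove grid-independent convergence for Gaussian fields. In optimization, \citet{CPW21} minimize a Laplacian quadratic form under sign constraints in nearly linear time. They precondition by a small core with trees attached \citep{Madry10} and compress the node functions that accumulate on the core. We borrow this architecture. Its steps do not transfer to sampling, because eliminating a node now requires an integral, and because a crude approximation of the potential cannot be repaired by iterative refinement. We replace them by two Gibbs samplers that contract in the maximum norm. One moves stiff clusters rigidly and mixes in logarithmic time for all convex node potentials. The other represents a convex potential as a mixture of piecewise linear potentials with few pieces.

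Section \ref{sec:prelim} fixes conventions and gives three general lemmas. Section \ref{sec:few} shows that few evaluations of each node potential suffice. Section \ref{sec:graphs} proves the almost-linear bound for scalar variables, and Section \ref{sec:general} extends it to \eqref{eq:target}. Section \ref{sec:discussion} discusses limitations and open questions. Appendices \ref{app:lemmas}--\ref{app:couplings} contain the remaining proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We write $n=|\cV|$ and $m=n+|E|$. For $A\succeq0$ let $\|x\|_A^2=x^TAx$. A function $V$ is \emph{$A$-convex} if $V-\frac12\|\cdot\|_A^2$ is convex. The Laplacian $L$ of a graph with weights $w_{uv}\ge0$ is defined by $\|x\|_L^2=\sum_{uv}w_{uv}(x_u-x_v)^2$. A Markov kernel $K$ sends a point $x$ to a law $K_x$, and a law $\mu$ to $\mu K$.

The \emph{cost} of an algorithm counts oracle calls and operations on real numbers: arithmetic, comparison, rounding, $\exp$, $\log$, and drawing a uniform or Gaussian number. Throughout, $N$ is an upper bound on $m,d,\kappa,U$ and $1/\varepsilon$, which we may take larger than any given constant. The notation $\tO$ hides powers of $\log N$. Implied constants and these powers may depend on the fixed exponents $\delta$ and $p$ below. We put $\Lambda=\lceil C\log N\rceil$ for a sufficiently large constant $C$.

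A quantity is \emph{negligible} if it can be made smaller than any prescribed power of $1/N$ by adjusting the constants of the algorithm. We use two elementary facts repeatedly. If two potentials with the same domain differ by a function of oscillation at most $\gamma$, their laws are within total variation distance $\gamma$. If polynomially many exact draws are replaced by draws of negligible total variation error, the law of the output changes negligibly. Outside an event of negligible probability, every subproblem below has data bounded by $N^{O(1)}$. On that event we stop and return an arbitrary point, so all cost bounds hold on every execution.

\subsection{Sampling Background}

We use the following known results.
\begin{enumerate}[label=(F\arabic*)]
\item If $V$ is convex and $G$-Lipschitz on $[0,1]^n$ and is given by a value oracle, the law proportional to $e^{-V}$ can be sampled within total variation distance $\varepsilon$ at cost polynomial in $n$ and $\log((2+G)/\varepsilon)$ \citep{LV06}.
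\item A real log-concave random variable $X$ with standard deviation $\sigma$ has density at most $1/\sigma$, and $\mathbb P(|X-\E X|>t\sigma)\le e^{1-t}$ \citep{LV07}.
\item Consider a connected graph with weights in $[N^{-O(1)},N^{O(1)}]$. At cost $\tO(m)$ and with negligible failure probability, one can solve a linear system in $L$ with negligible error \citep{ST14}, and one can compute a Laplacian $L'$ with $\tO(n)$ edges and $L\preceq L'\preceq2L$ \citep{SS11}.
\end{enumerate}

The \emph{Gibbs sampler of $(\pi,K)$} alternates two steps. It draws $\omega\sim K_x$, and then redraws $x$ from its conditional law given $\omega$ under $\pi(\rd x)K_x(\rd\omega)$. In the next two lemmas, $\pi\propto e^{-V}$ on a compact box, where $V$ is continuous and $A$-convex. The three lemmas of this section are proved in Appendix \ref{app:lemmas}.

\begin{lemma}[Strong data processing]\label{lem:sdpi}
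Let $B>0$, and suppose that $\KL(K_x\|K_{x'})\le\frac B2\|x-x'\|_A^2$ for all $x,x'$. Then $\KL(\mu K\|\pi K)\le\frac{B}{1+B}\KL(\mu\|\pi)$ for every $\mu$. In particular, if $V$ has oscillation $N^{O(1)}$, the Gibbs sampler of $(\pi,K)$ started from the uniform law has negligible error after $O((1+B)\log N)$ iterations.
\end{lemma}

The proof combines the displacement convexity argument of \citet{ALZ24} with the shifted composition rule of \citet{AC23}. The next lemma is known; see \citet{KMP24} for (a) and \citet{BGL14} for (b).

\begin{lemma}\label{lem:perturb}
Let $G$ be $b$-Lipschitz for the seminorm $\|\cdot\|_A$.
\begin{enumerate}[label=(\alph*)]
\item If $\nabla G$ is Lipschitz, then $\pi$ and the law proportional to $e^{-G}\pi$ have a coupling with $\|X-X'\|_A\le b$ almost surely.
\item $\E_\pi\exp(G-\E_\pi G)\le\exp(b^2/2)$.
\end{enumerate}
\end{lemma}

A \emph{node potential} is a function $h$ that is Lipschitz on a compact interval of positive length and equals $+\infty$ elsewhere. We set $h'=-\infty$ to the left of the interval and $h'=+\infty$ to its right. For a Laplacian $L$ and node potentials $h=(h_v)$, let
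\[
\pi_{L,h}(x)\propto\exp\Big(-\frac12\|x\|_L^2-\sum_vh_v(x_v)\Big),\qquad x\in\R^{\cV}.
\]
Two node potentials $h,\bar h$ are \emph{$\ell$-close} if
\[
h'(t)\ge\bar h'(s)\quad\text{and}\quad\bar h'(t)\ge h'(s)\qquad\text{for almost all $(s,t)$ with }t>s+\ell .
\]
For convex potentials, this says that the graphs of the derivatives are within horizontal distance $\ell$. The following lemma is a two-sided version of the comparison theorem of \citet{Holley74}.

\begin{lemma}[Maximum principle]\label{lem:max}
If $h_v$ and $\bar h_v$ are $\ell$-close for every $v$, then $\pi_{L,h}$ and $\pi_{L,\bar h}$ have a coupling with $\|X-\bar X\|_\infty\le\ell$ almost surely. The potentials need not be convex.
\end{lemma}

\section{Sampling with few evaluations of each potential}\label{sec:few}

\begin{assumption}\label{as:scalar}
The target is $\pi=\pi_{L,h}$, and the weights of $L$ are at most $U$. Each $h_v$ is a convex node potential that is $U$-Lipschitz on a given interval $I_v\subset[-U,U]$ and is accessed through a value oracle.
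\end{assumption}

We call such a target a \emph{scalar instance}. A potential is \emph{explicit} if it is piecewise linear and given by the list of its pieces. In Section \ref{sec:graphs} we merge nodes, and the potential of a merged node is a long sum that we can afford to evaluate only a few times. Interpolation does not solve this problem, since accuracy $1/n$ at each node can require of order $\sqrt n$ pieces. We use random piecewise linear potentials instead. The basic identity replaces a convex function by a single kink at a random location. It is a finite-slope version of slice sampling \citep{ES88}.

\begin{lemma}\label{lem:kink}
Let $\varphi:\R\to[0,c]$ be nondecreasing and right-continuous, with $c>0$. Suppose that the interval $J=[\inf\{\varphi>0\},\,\sup\{\varphi<c\}]$ has finite endpoints, and put $F(x)=\int_{-\infty}^x\varphi$. For each $x$,
\begin{equation}\label{eq:cdf}
\Phi(t\mid x)=
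\begin{cases}
\frac{\varphi(t)}c\exp\big(-\int_t^x(c-\varphi)\big),&t\le x,\\[3pt]
1-\big(1-\frac{\varphi(t)}c\big)\exp\big(-\int_x^t\varphi\big),&t\ge x
\end{cases}
\end{equation}
is the distribution function of a law on $J$. This law has density $t\mapsto e^{F(x)-c(x-t)_+}$ with respect to a measure that does not depend on $x$. Each of its quantiles is a $1$-Lipschitz function of $x$ that is constant on either side of $J$.
\end{lemma}
\begin{proof}
The two formulas agree at $t=x$, and $\Phi$ equals $0$ to the left of $J$ and $1$ to its right. Differentiating either formula in $t$ gives
\[
\Phi(\rd t\mid x)=e^{F(x)-c(x-t)_+}\cdot c^{-1}e^{-F(t)}\big[\rd\varphi(t)+\varphi(t)(c-\varphi(t))\,\rd t\big],
\]
which is a nonnegative measure of the stated form. Since $\varphi$ is nondecreasing, \eqref{eq:cdf} shows that $\Phi(t\mid x+a)\le\Phi(t\mid x)\le\Phi(t+a\mid x+a)$ for $a\ge0$. Hence the quantiles are nondecreasing and $1$-Lipschitz in $x$. Finally, $\varphi=0$ to the left of $J$ and $\varphi=c$ to its right, so \eqref{eq:cdf} does not change when $x$ moves within either side.
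\end{proof}

Fix a length $\ell>0$, a negligible $\tau>0$ and a set $S\subset\cV$. For each $v\in S$ we make the following construction, omitting the index $v$. Cut $I$ into cells of length at most $\ell$. On a cell $Q$, let $[a_Q,b_Q]$ be the smallest interval that contains $h'$ almost everywhere. Two points more than $\ell$ apart lie in different cells. By convexity of $h$,
\begin{equation}\label{eq:cellclose}
\text{a node potential on $I$ with derivative in $[a_Q,b_Q]$ on each cell $Q$ is $\ell$-close to $h$.}
\end{equation}

If $b_Q-a_Q\le2\tau$, replace $h'$ on $Q$ by $(a_Q+b_Q)/2$. Otherwise clip $h'$ on $Q$ to $[a_Q+\tau,b_Q-\tau]$. This defines a convex potential $\tilde h$ with $|\tilde h'-h'|\le\tau$. In the second case, we subdivide $[a_Q+\tau,b_Q-\tau]$ at its midpoint, at the points $a_Q+2^j\tau$ below the midpoint, and at the points $b_Q-2^j\tau$ above it. This gives $O(\log N)$ slope intervals $[\gamma_i,\gamma_i+c_i]$ per cell, and each satisfies
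\begin{equation}\label{eq:whitney}
[\gamma_i-c_i,\ \gamma_i+2c_i]\subset[a_Q,b_Q].
\end{equation}
Let $\varphi_i$ be the right-continuous version of $h'-\gamma_i$ clipped to $[0,c_i]$, and let $F_i$, $\Phi_i$ and $J_i\subset\overline Q$ be as in Lemma \ref{lem:kink}. Then $\tilde h=h^0+\sum_iF_i$, where $h^0$ is convex and is linear on each cell. For kink locations $\omega_i\in J_i$, define the explicit convex potential
\[
h^\omega(t)=h^0(t)+\sum_ic_i(t-\omega_i)_+ .
\]

For $v\notin S$ put $h_v^\omega=\tilde h_v=h_v$. From now on $i$ ranges over the slope intervals of all nodes, $v(i)$ is the node of $i$, and $\mathcal W=\prod_iJ_i$. By Lemma \ref{lem:kink}, Algorithm \ref{alg:kink} is an exact Gibbs sampler for $\pi_{L,\tilde h}$. This law is at negligible distance from $\pi$.

\begin{algorithm}[H]
\caption{A Gibbs sampler with random kinks}\label{alg:kink}
\begin{algorithmic}
\STATE \textbf{Input:} any $\omega\in\mathcal W$ and a number of iterations $T$
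\FOR{$T$ iterations}
\STATE Step 1: Sample $x\sim\pi_{L,h^\omega}$.
\STATE Step 2: Sample $\omega_i\sim\Phi_i(\cdot\mid x_{v(i)})$, independently for all $i$.
\ENDFOR
\STATE \textbf{Output:} $x\sim\pi_{L,h^\omega}$
\end{algorithmic}
\end{algorithm}

A kink responds to $x_v$ only while $x_v$ is in its cell. The next proposition turns this into a contraction when the marginals are spread over many cells.

\begin{proposition}\label{prop:kink}
Suppose that $\pi(x_v\in B)\le1/2$ for every $v\in S$ and every interval $B$ of length $5\ell$. Then the output of Algorithm \ref{alg:kink} is within total variation distance $2nU\ell\,2^{-T}$ of $\pi_{L,\tilde h}$.
\end{proposition}
\begin{proof}
Consider one iteration $\omega\to x\to\psi$. By Lemma \ref{lem:kink} and Bayes' rule, the law of $x$ given both $\omega$ and $\psi$ is $\pi_{L,\bar h}$, where $\bar h=h^\omega+h^\psi-\tilde h$ on $I$. This potential need not be convex, but we claim that it is $\ell$-close to $h$.

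For $v\notin S$ the claim is clear. For $v\in S$, take a point $t$ of a cell $Q$, outside a null set. The difference $c_i\one\{t>\omega_i\}-\varphi_i(t)$ vanishes unless $\gamma_i<h'(t)<\gamma_i+c_i$, and at most one $i$ satisfies this condition. If none does, then $\bar h'(t)=\tilde h'(t)\in[a_Q,b_Q]$. If $i$ does, then the derivatives of $h^\omega$, $h^\psi$ and $\tilde h$ at $t$ all lie in $[\gamma_i,\gamma_i+c_i]$, so $\bar h'(t)\in[a_Q,b_Q]$ by \eqref{eq:whitney}. The claim follows from \eqref{eq:cellclose}. Lemma \ref{lem:max} now gives, for every $i$,
\begin{equation}\label{eq:bridge}
\mathbb P\big(\operatorname{dist}(x_{v(i)},J_i)\le\ell\ \big|\ \omega,\psi\big)\le\pi\big(\operatorname{dist}(x_{v(i)},J_i)\le2\ell\big)\le\tfrac12 .
\end{equation}

Let $P$ be the transition operator of the chain on $\mathcal W$. Take $\omega,\hat\omega\in\mathcal W$ with $\|\omega-\hat\omega\|_\infty=\theta\le\ell$. The potentials $h^\omega$ and $h^{\hat\omega}$ are $\theta$-close, so Step 1 can be coupled with $\|x-\hat x\|_\infty\le\theta$. Using the same independent uniform quantile levels in Step 2, we get from Lemma \ref{lem:kink} that
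\[
|\psi_i-\hat\psi_i|\le\theta\,\one\{\operatorname{dist}(x_{v(i)},J_i)\le\ell\}.
\]
Let $G$ be smooth, with bounded Hessian and $\|\nabla G\|_1\le1$. Expand $G$ around $\psi$, condition on $\psi$, and apply \eqref{eq:bridge}:
\[
|PG(\omega)-PG(\hat\omega)|\le\theta\,\E\sum_i|\partial_iG(\psi)|\,\one\{\operatorname{dist}(x_{v(i)},J_i)\le\ell\}+C_G\theta^2\le\frac\theta2+C_G\theta^2 .
\]
The set $\mathcal W$ is convex and $C_G$ depends only on $G$, so subdividing a segment removes the quadratic term. Every function on $\mathcal W$ that is $1$-Lipschitz for $\|\cdot\|_\infty$ is a uniform limit of such $G$. Hence $P$ halves Lipschitz constants for $\|\cdot\|_\infty$.

For any event $B$, the function $\omega\mapsto\pi_{L,h^\omega}(B)$ has Lipschitz constant at most $\sum_ic_i\le2nU$, and its stationary mean is $\pi_{L,\tilde h}(B)$. Since $\mathcal W$ has diameter at most $\ell$, the result follows.
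\end{proof}

The marginals are unknown and may have very different widths. We find the wide ones from pilot samples and postpone the others to a finer scale.

\begin{theorem}[Few evaluations suffice]\label{thm:few}
Fix $\delta>0$. A scalar instance can be sampled with negligible error using $\tO(N^\delta)$ evaluations of each $h_v$, $\tO(nN^\delta)$ further operations, and $\tO(1)$ draws from scalar instances with the same $L$ and $U$ whose potentials are explicit with $\tO(N^\delta)$ pieces.
\end{theorem}
\begin{proof}
First replace each $h_v$ by its linear interpolant on a uniform grid of $N^{O(1)}$ points, which we do not store. The error is negligible. A one-sided derivative now costs $O(1)$ evaluations, and the intervals $J_i$ can be found by binary search. On $J_i$, the function $F_i$ is $h$ minus an affine function. Hence the quantiles of \eqref{eq:cdf} can be computed with negligible error by $O(\log N)$ bisection steps, and this error changes $\pi_{L,h^\omega}$ negligibly.

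We use a recursive procedure. Its input is a scalar instance $\pi$, a set $R\subset\cV$ and a width $W$, such that $|I_v|\le W$ for $v\in R$ and $h_v$ is explicit for $v\notin R$. Initially $R=\cV$ and $W=2U$. If $nUW$ is negligible, we replace the potentials on $R$ by constants and make one draw. Otherwise put
\[
\ell=\frac{W}{800\Lambda^2N^\delta},
\]
and cut each $I_v$, $v\in R$, into $\tO(N^\delta)$ cells of length at most $\ell$.

\emph{Pilot samples.} Draw $\Lambda$ independent samples $Y^1,\dots,Y^\Lambda$ from the instance in which the potentials on $R$ are interpolated linearly on these cells. By \eqref{eq:cellclose} and Lemma \ref{lem:max}, there are independent $X^j\sim\pi$ with $\|X^j-Y^j\|_\infty\le\ell$. Let $\mu_v$ and $\sigma_v$ be the mean and standard deviation of $x_v$ under $\pi$. By (F2), outside an event of probability $n(\Lambda e^{1-\Lambda}+2^{1-\Lambda})$, the following holds for all $v$: every $X^j_v$ is within $\Lambda\sigma_v$ of $\mu_v$, and two of them differ by at least $\sigma_v/4$. On this event, the range $s_v=\max_jY_v^j-\min_jY_v^j$ satisfies
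\[
\sigma_v/4-2\ell\le s_v\le2\Lambda\sigma_v+2\ell .
\]

\emph{Wide and narrow nodes.} Let $S=\{v\in R:s_v\ge42\Lambda\ell\}$. For $v\in S$ we have $\sigma_v\ge20\ell$, so every interval of length $5\ell$ has marginal probability at most $1/4$. For $v\in R\setminus S$ we have $\sigma_v\le176\Lambda\ell$. The interval of radius $400\Lambda^2\ell$ around $Y_v^1$ then contains $[\mu_v-\Lambda\sigma_v,\mu_v+\Lambda\sigma_v]$, and we intersect $I_v$ with it. By (F2) this changes $\pi$ negligibly. The new instance therefore satisfies the hypothesis of Proposition \ref{prop:kink}.

\emph{Recursion.} Run Algorithm \ref{alg:kink} on the new instance with $T=O(\log N)$. In $\pi_{L,h^\omega}$ the potentials outside $R\setminus S$ are explicit, and the other intervals have length at most $WN^{-\delta}$. Each draw from $\pi_{L,h^\omega}$ is made by a recursive call with the set $R\setminus S$ and the width $WN^{-\delta}$.

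The recursion has depth $O(1/\delta)$ and branching $O(\log N)$, so there are $\tO(1)$ calls in total. Each makes $\tO(1)$ draws from explicit instances and uses $\tO(N^\delta)$ evaluations and operations per node.
\end{proof}

\section{Gibbs sampling over arbitrary graphs}\label{sec:graphs}

\begin{assumption}\label{as:cluster}
The nodes are partitioned into clusters $C$, each with a root $r(C)\in C$, and $H=H_0+\sum_CH_C$. Here $H_C$ is the Laplacian of a graph on $C$, and $H_0$ is the Laplacian of a graph on the roots, called the \emph{core}. If $D_C$ is the weighted degree of $r(C)$ in the core, then
\begin{equation}\label{eq:stiff}
8D_C\,(x_v-x_{r(C)})^2\le\|x\|_{H_C}^2\qquad\text{for all $x$, all $C$ and all }v\in C .
\end{equation}
\end{assumption}

Condition \eqref{eq:stiff} says that each cluster is stiffer than its connection to the rest of the graph. We first treat such graphs, and then use them to precondition all others. Algorithm \ref{alg:cluster} alternates updates inside the clusters with the coarse move of \citet{GS89}. It can also be read as an interweaving of centered and non-centered updates \citep{YM11}. The weights of the core are denoted by $w_e$.

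\begin{algorithm}[H]
\caption{A Gibbs sampler over a clustered graph}\label{alg:cluster}
\begin{algorithmic}
\STATE \textbf{Input:} a scalar instance $\pi_{H,h}$, any $x\in\prod_vI_v$, and a number of iterations $T$
\FOR{$T$ iterations}
\STATE Step 1: For each core edge $e=rr'$, sample $z_e\sim\cN\big(\frac{x_r+x_{r'}}2,\frac1{4w_e}\big)$.
\STATE Step 2: For each cluster $C$, sample $x_C$ from the density proportional to
\[
\exp\Big(-\sum_{v\in C}h_v(x_v)-\tfrac12\|x\|_{H_C}^2-\sum_{e\ni r(C)}w_e(x_{r(C)}-z_e)^2\Big).
\]
\STATE Step 3: Put $\xi_v=x_v-x_{r(C)}$ for $v\in C$, and $F_C(t)=\sum_{v\in C}h_v(t+\xi_v)$. Sample new root values from $\pi_{H_0,F}$, and set $x_v=x_{r(C)}+\xi_v$.
\ENDFOR
\STATE \textbf{Output:} $x$
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:cluster}
Under Assumption \ref{as:cluster}, for $T\ge1$ the output of Algorithm \ref{alg:cluster} is within total variation distance $2^{2-T}U(\sum_ew_e)^{1/2}$ of $\pi_{H,h}$.
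\end{proposition}
\begin{proof}
Since $(a-z)^2+(b-z)^2=2(z-\frac{a+b}2)^2+\frac12(a-b)^2$, Steps 1 and 2 form a Gibbs update of a joint law of $(x,z)$ with marginal $\pi_{H,h}$. The forms $\|x\|_{H_C}^2$ depend only on $\xi$, so Step 3 samples $\pi_{H,h}$ conditionally on $\xi$. Thus $\pi_{H,h}$ is invariant.

Take two copies of the chain whose root values differ by at most $\ell$. With the same noise in Step 1, we have $|z_e-\hat z_e|\le\ell$. The potential in Step 2 is $A$-convex for $\|x\|_A^2=\|x\|_{H_C}^2+2D_Cx_{r(C)}^2$. Up to a constant, the two potentials differ by $2x_{r(C)}\sum_{e\ni r(C)}w_e(z_e-\hat z_e)$, which is $\sqrt{2D_C}\,\ell$-Lipschitz for $\|\cdot\|_A$. By Lemma \ref{lem:perturb}(a) and \eqref{eq:stiff}, we can couple Step 2 so that
\[
8D_C(\xi_v-\hat\xi_v)^2\le\|x-\hat x\|_A^2\le2D_C\ell^2 .
\]
If $D_C=0$, the two laws coincide and we use the same sample. In all cases $\|\xi-\hat\xi\|_\infty\le\ell/2$.

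If $t>s+\ell/2$, then $t+\xi_v>s+\hat\xi_v$ and $t+\hat\xi_v>s+\xi_v$ for all $v$. Since each $h_v$ is convex, $F_C$ and $\hat F_C$ are $(\ell/2)$-close. Their domains have positive length almost surely. By Lemma \ref{lem:max}, we can couple Step 3 so that the new root values differ by at most $\ell/2$.

Start one copy from $\pi_{H,h}$. After $T-1$ iterations the root values differ by at most $\ell=2^{2-T}U$. The Gaussian laws in the next Step 1 are then within total variation distance $\ell(\sum_ew_e)^{1/2}$, and the rest of the iteration depends only on $z$.
\end{proof}

\begin{proposition}\label{prop:graph}
Let $L$ be the Laplacian of a connected graph with weights in $[N^{-O(1)},N^{O(1)}]$, and let $1\le k\le m$. At cost $\tO(mk^2)$ and with negligible failure probability, one can construct $H$ satisfying Assumption \ref{as:cluster} such that every cluster has at most $2k$ nodes, the core has $\tO(m/k)$ nodes and edges, and
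\[
2L\preceq H\preceq O(k\log N)\,L .
\]
\end{proposition}
\begin{proof}
We form the clusters from a hierarchy of low-diameter decompositions. The construction is in Appendix \ref{app:graph}.
\end{proof}

A problem of size $m$ thus reduces to about $k$ problems of size about $m/k$. Theorem \ref{thm:few} ensures that the smaller problems are also cheaper to solve, although their potentials involve all the original terms.

\begin{theorem}[Almost-linear time for scalar variables]\label{thm:scalar}
For every $\delta>0$ there is an algorithm that, under Assumption \ref{as:scalar}, returns a sample within total variation distance $\varepsilon$ of $\pi_{L,h}$ at cost $O(mN^\delta)$.
\end{theorem}
\begin{proof}
Call $p\ge1$ \emph{admissible} if, for every $\delta>0$, scalar instances can be sampled at cost $O(m^pN^\delta)$. Since $\delta$ is arbitrary, the same bound then holds for instances with data of size $N^{O(1)}$ and with negligible error. By (F1), applied after rescaling the box, some finite $p$ is admissible. We show that if $p>1$ is admissible, then so is
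\begin{equation}\label{eq:boot}
p'=p-\frac{(p-1)^2}{3p-1}.
\end{equation}
The iterates of this map decrease to $1$. Since $m\le N$, this proves the theorem.

An explicit potential can be evaluated by binary search. Hence Theorem \ref{thm:few} and the admissibility of $p$ give, for every $\delta>0$, a sampler $\mathcal A$ of cost $O(m^pN^\delta)$ that evaluates each node potential only $O(N^\delta)$ times.

Given an instance, add a negligible weight to every edge and along a spanning path. This changes the target negligibly and makes Proposition \ref{prop:graph} applicable. Construct $H$, and put $M=H-L$. We use the Gaussian augmentation $K_x=\cN(Mx,M)$ \citep{GY95}, which is a preconditioned proximal sampler. It satisfies
\[
\KL(K_x\|K_{x'})=\tfrac12\|x-x'\|_M^2\le O(k\log N)\,\|x-x'\|_L^2 .
\]
The potential of $\pi_{L,h}$ is $L$-convex, so by Lemma \ref{lem:sdpi}, $\tO(k)$ Gibbs iterations suffice. The density of $K_x$ with respect to $K_0$ is $y\mapsto\exp(y^Tx-\frac12\|x\|_M^2)$. The law of $x$ given $y$ is therefore the scalar instance with Laplacian $H$ and potentials $h_v(t)-y_vt$. By Proposition \ref{prop:cluster}, $O(\log N)$ iterations of Algorithm \ref{alg:cluster} sample it with negligible error. It remains to count the cost of each step.

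\emph{Drawing $y$.} Generate $\zeta\sim\cN(0,H)$ with one Gaussian number per edge of $H$. Then $(\ide-LH^+)^{1/2}\zeta$ has covariance $M$, where $H^+$ is the pseudoinverse and the square root is given by the binomial series. Since $L\preceq H/2$, truncating after $O(\log N)$ terms gives negligible error. The graph $H$ has $\tO(mk)$ edges, so by (F3) the cost is $\tO(mk)$. A negligible numerical error in $y$ changes the law of $x$ given $y$ negligibly.

\emph{Steps 1 and 2.} Step 1 costs $\tO(m/k)$. Each draw in Step 2 is a scalar instance with at most $|C|^2$ nodes and edges. With $\mathcal A$, the total cost is $O(\sum_C|C|^{2p}N^\delta)=O(mk^{2p-1}N^\delta)$.

\emph{Step 3.} On the core, $\mathcal A$ performs $\tO((m/k)^pN^\delta)$ operations and evaluates each $F_C$ only $O(N^\delta)$ times. One evaluation of $F_C$ costs $O(|C|)$, so all of them together cost $O(nN^\delta)$.

The whole algorithm therefore costs
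\[
\tO\big((mk^{2p}+m^pk^{1-p})N^\delta\big).
\]
With $k=m^{(p-1)/(3p-1)}$, both terms in the inner parentheses equal $m^{p'}$. Hence the exponent \eqref{eq:boot} is admissible.
\end{proof}

\section{Vector variables and non-quadratic couplings}\label{sec:general}

\begin{assumption}\label{as:general}
In \eqref{eq:target}, each $h_{v,a}$ is as in Assumption \ref{as:scalar}. Each $f_v$ and each $g_{uv}$ is $\beta$-smooth and $(\beta/\kappa)$-strongly convex on $\R^d$, for a known $\beta\in[0,U]$ that may depend on the term. Its gradient at the origin has norm at most $U$, and it is accessed through value and gradient oracles.
\end{assumption}

Terms with $\beta=0$ are affine, and we absorb them into $h(x)=\sum_{v,a}h_{v,a}(x_{v,a})$. We write each remaining term as $g_e(z_e(x))$, where $z_e(x)$ is $x_v$ or $x_u-x_v$, and denote its smoothness constant by $\beta_e$. Let $\Omega$ be the box on which $h$ is finite.

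Call a target \emph{quadratic} if every $g_e$ has the form $a_e\|z\|_2^2+b_e^Tz$ with $a_e\ge0$. Such a target is a product of $d$ scalar instances, so Theorem \ref{thm:scalar} samples it at cost $O(dmN^\delta)$. We reduce \eqref{eq:target} to quadratic targets by writing smooth factors as mixtures of Gaussian ones. The mixing variable is a Poisson process, as in the minibatch Gibbs sampler of \citet{ZD19}, but its intensity comes from the heat flow. Let $P_t$ denote convolution with $\cN(0,t\ide)$.

\begin{lemma}\label{lem:poisson}
Let $r:\R^d\to\R$ have a $B$-Lipschitz gradient. Let $t_j=2^jt_0$ for $0\le j\le J$, and put $\tilde r=P_{t_0}r-P_{t_J}r$. There is a kernel $K$ from $z\in\R^d$ to finite sets $\omega$ of pairs $(j,s)\in\{0,\dots,J-1\}\times\R^d$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item As a function of $z$, the likelihood of $\omega$ is proportional to $e^{\tilde r(z)}\prod_{(j,s)\in\omega}e^{-\|z-s\|_2^2/(2t_j)}$.
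\item $\KL(K_z\|K_{z'})\le\frac12(Jd+2)B\|z-z'\|_2^2$.
\item $K_z$ can be sampled by thinning a Poisson number of proposals, with mean at most $Bdt_J$. Each proposal needs $O(d)$ operations and three values of $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix \ref{app:poisson}.
\end{proof}

The lemma is useful when $P_{t_J}r$ is nearly constant for a moderate $t_J$, as happens for periodic $r$. We therefore replace each Taylor remainder by a periodic function. Fix a radial $C^2$ function $\chi:\R^d\to[0,1]$ that equals $1$ on the unit ball and $0$ outside the ball of radius $2$, with a piecewise polynomial profile that does not depend on $d$. For a $\beta$-smooth convex term $g$, a radius $\rho$ and a center $c\in\R^d$, put
\begin{gather*}
q^c(u)=\chi(u/\rho)\big[g(c+u)-g(c)-\nabla g(c)^Tu\big],\\
r^c(z)=\sum_{k\in\mathbb Z^d}q^c(z-c-4\rho k),\qquad g^c(z)=\nabla g(c)^Tz+r^c(z).
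\end{gather*}
At most one summand is nonzero at any $z$, and $g^c-g$ is constant on the ball of radius $\rho$ around $c$.

For $\|u\|_2\le2\rho$, the bracket is at most $2\beta\rho^2$ and is $4\beta\rho$-Lipschitz in $u$ and in $c$. Its gradient in $u$ has norm at most $2\beta\rho$ and is $2\beta$-Lipschitz in $u$ and in $c$. By the product rule, there is an absolute constant $C_0$ such that
\begin{equation}\label{eq:liprc}
\nabla g^c(z)\text{ is $C_0\beta$-Lipschitz in $z$ and in $c$.}
\end{equation}
Put $B_e=C_0\beta_e$, $\rho_e=\Lambda\sqrt{d/B_e}$ and $\|x\|_A^2=\sum_eB_e\|z_e(x)\|_2^2$. For $y=(y_e)$ and $\bar x\in\Omega$, define
\begin{align*}
\pi^y(x)&\propto\exp\Big(-h(x)-\sum_e\big[g_e(z_e(x))+2B_e\|z_e(x)-y_e\|_2^2\big]\Big),\\
\nu^y_{\bar x}(x)&\propto\exp\Big(-h(x)-\sum_e\big[g_e^{z_e(\bar x)}(z_e(x))+2B_e\|z_e(x)-y_e\|_2^2\big]\Big).
\end{align*}
The two densities are proportional near $\bar x$. A good center $\bar x$ can be found by iteration.

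\begin{lemma}\label{lem:center}
For any $y$ and any $x^0\in\Omega$, the chain $x^{i+1}\sim\nu^y_{x^i}$ is at negligible total variation distance from $\pi^y$ after $O(\log N)$ steps.
\end{lemma}
\begin{proof}
The chain is a contraction, so two consecutive states are eventually close along every term. The details are in Appendix \ref{app:center}.
\end{proof}

\begin{theorem}[Almost-linear time for the general model]\label{thm:main}
For every $\delta>0$ there is an algorithm that, under Assumption \ref{as:general}, returns a sample within total variation distance $\varepsilon$ of \eqref{eq:target} at cost $O(\kappa d^4mN^\delta)$.
\end{theorem}
\begin{proof}
The potential of $\pi$ is $A/(C_0\kappa)$-convex. The kernel that draws independent $y_e\sim\cN(z_e(x),\ide/(4B_e))$ has $\KL(K_x\|K_{x'})=2\|x-x'\|_A^2$, and the law of $x$ given $y$ is $\pi^y$. By Lemmas \ref{lem:sdpi} and \ref{lem:center}, it suffices to make $\tO(\kappa)$ draws from laws of the form $\nu^y_{\bar x}$.

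Fix such a law and a term $e$, and write $r=r_e^{z_e(\bar x)}$, $B=B_e$ and $\rho=\rho_e$. Take $t_J=\Lambda\rho^2$, and take $J=O(\log N)$ so large that $Bdt_0$ is negligible. Then $|P_{t_0}r-r|\le Bdt_0/2$ is negligible. The function $r$ has period $4\rho$ in each coordinate and is bounded by $O(d\Lambda^2)$. The operator $P_{t_J}$ multiplies its $k$-th Fourier coefficient by at most $e^{-\Lambda\|k\|_2^2}$. Since
\[
\sum_{k\in\mathbb Z^d\setminus\{0\}}e^{-\Lambda\|k\|_2^2}\le(1+3e^{-\Lambda})^d-1,
\]
the oscillation of $P_{t_J}r$ is negligible. We may therefore replace $r$ by $\tilde r$ in every term.

The gradient of $\tilde r$ is $2B$-Lipschitz, so the resulting potential is $2A$-convex. Apply the kernel of Lemma \ref{lem:poisson} independently to each $z_e(x)$. By part (b) and Lemma \ref{lem:sdpi}, the Gibbs sampler for this kernel needs $\tO(d)$ iterations. By part (a), the factors $e^{-\tilde r}$ cancel in the conditional law of $x$, which is therefore a quadratic target. By part (c), each term needs $\tO(Bdt_J)=\tO(d^2)$ proposals, except with negligible probability. One iteration thus costs $\tO(md^3+dmN^\delta)$, and there are $\tO(\kappa d)$ iterations in total.
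\end{proof}

\begin{example}
Consider the model of \citet{Yuan23}, with couplings $\sigma_{uv}\|x_u-x_v\|_2^2/(2\eta)$ for $\sigma_{uv},\eta\in(0,1]$, on a graph that need not be bipartite. Let the node terms $f_v$ satisfy Assumption \ref{as:general} and be $(1/U)$-strongly convex. The mode has norm at most $\sqrt n\,U^2$, so by strong log-concavity all but a negligible mass lies in a box of polynomial size. Let $h$ be the constraint to this box. Theorem \ref{thm:main} gives the cost
\[
O\Big(\kappa d^4m\Big(\frac{\kappa dmU}{\eta\varepsilon}\Big)^{\delta}\Big)
\]
for every $\delta>0$. In contrast, the plain Gibbs sampler needs of order $1/\eta$ sweeps already for two nodes with $f_v(t)=t^2/2$ and $\sigma_{uv}=1$, because each sweep multiplies the mean by $(1+\eta)^{-2}$.
\end{example}

\section{Discussion}\label{sec:discussion}

We have shown that a network with quadratic or well-conditioned couplings and arbitrary separable convex node potentials can be sampled in almost the time needed to read it. This is an asymptotic result in a real-number model. The constants and logarithmic factors grow quickly as $\delta\to0$, and we do not claim that the full recursion is practical. The following questions remain open.
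\begin{itemize}
\item Can $N^\delta$ be replaced by a power of $\log N$? Our dependence on $U$ and $1/\varepsilon$ is subpolynomial but not polylogarithmic. The recursion is also sequential, so it does not give a fast distributed algorithm.
\item Can the couplings be arbitrary convex functions? This would cover order polytopes, and hence random linear extensions. Our preconditioning step needs a quadratic lower bound on each coupling.
\item Can non-smooth node potentials on $\R^d$ be allowed without separability, at a cost polynomial in $d$? Lemma \ref{lem:max} uses the order of the real line.
\end{itemize}

\begin{thebibliography}{99}
\small
\bibitem[Altschuler and Chewi(2023)]{AC23} J. M. Altschuler and S. Chewi. Shifted composition I: Harnack and reverse transport inequalities. arXiv:2311.14520, 2023.
\bibitem[Ascolani et~al.(2024)]{ALZ24} F. Ascolani, H. Lavenant, and G. Zanella. Entropy contraction of the Gibbs sampler under log-concavity. arXiv:2410.00858, 2024.
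\bibitem[Bakry et~al.(2014)]{BGL14} D. Bakry, I. Gentil, and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem[Chen et~al.(2021)]{CPW21} L. Chen, R. Peng, and D. Wang. $\ell_2$-norm flow diffusion in near-linear time. arXiv:2105.14629, 2021.
\bibitem[Chen et~al.(2022)]{CCSW22} Y. Chen, S. Chewi, A. Salim, and A. Wibisono. Improved analysis for a proximal algorithm for sampling. In \emph{COLT}, 2022.
\bibitem[Cheng et~al.(2014)]{Cheng14} D. Cheng, Y. Cheng, Y. Liu, R. Peng, and S.-H. Teng. Scalable parallel factorizations of SDD matrices and efficient sampling for Gaussian graphical models. arXiv:1410.5392, 2014.
\bibitem[Edwards and Sokal(1988)]{ES88} R. G. Edwards and A. D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D}, 38, 1988.
\bibitem[Garg et~al.(1996)]{GVY96} N. Garg, V. V. Vazirani, and M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. \emph{SIAM J. Comput.}, 25, 1996.
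\bibitem[Geman and Yang(1995)]{GY95} D. Geman and C. Yang. Nonlinear image recovery with half-quadratic regularization. \emph{IEEE Trans. Image Process.}, 4, 1995.
\bibitem[Goodman and Sokal(1989)]{GS89} J. Goodman and A. D. Sokal. Multigrid Monte Carlo method. Conceptual foundations. \emph{Phys. Rev. D}, 40, 1989.
\bibitem[Guo et~al.(2026)]{Guo26} W. Guo, B. Yuan, Y. He, J. Liang, M. Tao, and Y. Chen. Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442, 2026.
\bibitem[Holley(1974)]{Holley74} R. Holley. Remarks on the FKG inequalities. \emph{Comm. Math. Phys.}, 36, 1974.
\bibitem[Kazashi et~al.(2024)]{KMS24} Y. Kazashi, E. H. M\"uller, and R. Scheichl. Multigrid Monte Carlo revisited: Theory and Bayesian inference. arXiv:2407.12149, 2024.
\bibitem[Khudiakova et~al.(2024)]{KMP24} K. A. Khudiakova, J. Maas, and F. Pedrotti. $L^\infty$-optimal transport of anisotropic log-concave measures and exponential convergence in Fisher's infinitesimal model. arXiv:2402.04151, 2024.
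\bibitem[Kook and Vempala(2026)]{KV26} Y. Kook and S. S. Vempala. Thin-shell stability of Gaussian cooling: logconcave sampling with sesteric complexity from a cold start. arXiv:2609.15884, 2026.
\bibitem[Lee et~al.(2021)]{LST21} Y. T. Lee, R. Shen, and K. Tian. Structured logconcave sampling with a restricted Gaussian oracle. In \emph{COLT}, 2021.
\bibitem[Liu and Chewi(2026)]{LC26} L. Liu and S. Chewi. A proximal gradient algorithm for composite log-concave sampling. arXiv:2605.12461, 2026.
\bibitem[Lov\'asz and Vempala(2006)]{LV06} L. Lov\'asz and S. Vempala. Fast algorithms for logconcave functions: Sampling, rounding, integration and optimization. In \emph{FOCS}, 2006.
\bibitem[Lov\'asz and Vempala(2007)]{LV07} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, 30, 2007.
\bibitem[Madry(2010)]{Madry10} A. Madry. Fast approximation algorithms for cut-based problems in undirected graphs. In \emph{FOCS}, 2010.
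\bibitem[McCann(1997)]{McCann97} R. J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.}, 128, 1997.
\bibitem[OpenAI(2026)]{OpenAI26} OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math, 2026.
\bibitem[Rue et~al.(2009)]{RMC09} H. Rue, S. Martino, and N. Chopin. Approximate Bayesian inference for latent Gaussian models by using integrated nested Laplace approximations. \emph{J. R. Stat. Soc. B}, 71, 2009.
\bibitem[Spielman and Srivastava(2011)]{SS11} D. A. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 40, 2011.
\bibitem[Spielman and Teng(2014)]{ST14} D. A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. \emph{SIAM J. Matrix Anal. Appl.}, 35, 2014.
\bibitem[Vono et~al.(2022)]{VPD22} M. Vono, D. Paulin, and A. Doucet. Efficient MCMC sampling with dimension-free convergence rate using ADMM-type splitting. \emph{J. Mach. Learn. Res.}, 23, 2022.
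\bibitem[Yu and Meng(2011)]{YM11} Y. Yu and X.-L. Meng. To center or not to center: That is not the question. \emph{J. Comput. Graph. Statist.}, 20, 2011.
\bibitem[Yuan et~al.(2023)]{Yuan23} B. Yuan, J. Fan, J. Liang, A. Wibisono, and Y. Chen. On a class of Gibbs sampling over networks. In \emph{COLT}, 2023.
\bibitem[Zhang and De~Sa(2019)]{ZD19} R. Zhang and C. De Sa. Poisson-minibatching for Gibbs sampling with convergence rate guarantees. In \emph{NeurIPS}, 2019.
\end{thebibliography}

\appendix

\section{Supplementary lemmas}\label{app:lemmas}

\subsection{Proof of Lemma \ref{lem:sdpi}}

Assume that $\KL(\mu\|\pi)<\infty$. Let $X\sim\mu$, and let $T$ be the optimal transport map from $\mu$ to $\pi$ for the Euclidean quadratic cost. Put $\theta=1/(1+B)$, $X_\theta=(1-\theta)X+\theta T(X)$ and $D=\E\|X-T(X)\|_A^2$. Let $\mu_\theta$ be the law of $X_\theta$. The negative entropy is convex along this interpolation \citep{McCann97}, and $V$ is $A$-convex. Hence
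\[
\KL(\mu_\theta\|\pi)\le(1-\theta)\KL(\mu\|\pi)-\tfrac12\theta(1-\theta)D .
\]
Since $T$ is monotone and $\theta<1$, the point $X_\theta$ determines $X$. Draw $\omega\sim K_X$, and compare the law of $(X_\theta,\omega)$ with $\pi(\rd x)K_x(\rd\omega)$. Data processing and the chain rule give
\[
\KL(\mu K\|\pi K)\le\KL(\mu_\theta\|\pi)+\E\,\KL(K_X\|K_{X_\theta})\le\KL(\mu_\theta\|\pi)+\tfrac12B\theta^2D .
\]
The terms containing $D$ cancel because $B\theta=1-\theta$. This proves the first claim.

The second step of the Gibbs sampler does not increase the divergence. The divergence of the uniform law from $\pi$ is at most the oscillation of $V$. Pinsker's inequality completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:perturb}}

Suppose first that $A\succ0$ and that $V$ is defined on the whole space with a Lipschitz gradient. After a linear change of variables, $A=\ide$. Part (b) is then the Herbst bound for a $1$-strongly log-concave law. For (a), run the Langevin diffusions for $V$ and $V+G$ with the same Brownian motion, each from its stationary law. Their difference $\Delta$ satisfies
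\[
\frac{\rd}{\rd t}\frac12\|\Delta\|_2^2\le-\|\Delta\|_2^2+b\|\Delta\|_2 .
\]
Thus $\limsup_{t\to\infty}\|\Delta\|_2\le b$, and any weak limit point of the joint laws is the required coupling.

In general, extend $V-\frac12\|\cdot\|_A^2$ by $+\infty$ outside the box and replace it by its Moreau envelope with parameter $\gamma$. Replace $A$ by $A+\gamma\ide$. The function $G$, extended to the whole space if necessary, remains $b$-Lipschitz. As $\gamma\to0$ the densities converge, with a Gaussian dominating function, and both conclusions pass to the limit. \qed

\subsection{Proof of Lemma \ref{lem:max}}

Clip all the derivatives $h_v'$ and $\bar h_v'$ to $[-R,R]$, where $R$ exceeds their Lipschitz bounds. Then convolve them with one smooth, compactly supported probability density. Both operations preserve the inequalities that define $\ell$-closeness. Call the resulting smooth functions $\phi_v$ and $\bar\phi_v$. For $\gamma>0$, consider the Langevin diffusion
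\[
\rd X_v=-\big[(LX)_v+\phi_v(X_v)+\gamma X_v\big]\rd t+\sqrt2\,\rd W_v ,
\]
and the diffusion $\bar X$ with $\bar\phi$ in place of $\phi$. Use the same Brownian motion, and start each process from its stationary law.

Let $\Delta=X-\bar X$, and suppose that $\Delta_v=\|\Delta\|_\infty>\ell$. Then $(L\Delta)_v\ge0$ and $\phi_v(X_v)\ge\bar\phi_v(\bar X_v)$, so $\rd\Delta_v/\rd t\le-\gamma\Delta_v$. The case $\Delta_v=-\|\Delta\|_\infty$ is symmetric. Hence $\limsup_{t\to\infty}\|\Delta\|_\infty\le\ell$, and a weak limit point couples the two stationary laws within distance $\ell$.

Finally, let $\gamma\to0$, remove the smoothing, and let $R\to\infty$. By dominated convergence the stationary laws tend to $\pi_{L,h}$ and $\pi_{L,\bar h}$. The existence of a coupling within distance $\ell$ is preserved under weak limits. \qed

\section{Construction of the clustered graph}\label{app:graph}

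We prove Proposition \ref{prop:graph}. Here $w_e$ denotes the weights of $L$, and edge $e$ is given length $1/w_e$. We use region growing \citep{GVY96} in the following form. For any $D>0$, a graph with $m'\le N$ nodes and edges can be partitioned at cost $\tO(m')$ so that each part has a spanning tree of diameter at most $D$, and the edges between parts have total weight $O(m'\log N/D)$.

\emph{The hierarchy.} Start from the single part $\cV$ and refine repeatedly, with $D=2^j$ for decreasing integers $j$, until all parts are singletons. There are $J=O(\log N)$ levels. Each part $X$ of level $j$ has a spanning tree $T_X$ of diameter at most $2^j$. Let $j(e)$ be the lowest level at which the endpoints of $e$ lie in one part, and define the load
\[
\lambda(v)=1+\sum_{e\ni v}w_e2^{j(e)},\qquad\lambda(X)=\sum_{v\in X}\lambda(v).
\]
The edges with $j(e)=j$ are cut when level $j-1$ is formed, so their total weight is $O(2^{-j}m\log N)$. Hence $\lambda(\cV)=O(m\log^2N)$.

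\emph{The clusters.} Call a part \emph{heavy} if it is the top part or its load exceeds $k$, and \emph{light} otherwise. Each heavy singleton at the bottom level is a cluster. Every other node lies in a unique light part with a heavy parent.

For each heavy part $X$, choose a representative node in each of its light children. Order these children by the positions of their representatives in a depth-first preorder of $T_X$. Split the list greedily into consecutive groups of load at most $2k$, so that all but the last have load more than $k$. The union of each group is a cluster, and its root is any one of its representatives.

Every cluster has at most $2k$ nodes. Each level has at most $\lambda(\cV)/k$ parts of load more than $k$. The number of clusters is therefore at most $1+(J+1)\lambda(\cV)/k=\tO(m/k)$.

\emph{Local energies.} For a tree $T$, let $\mathcal E_T(x)=\sum_{uv\in T}w_{uv}(x_u-x_v)^2$. Let $C$ be a cluster formed from children $Y$ of a heavy part $X$ of level $j$. Let $T_C'$ be the smallest subtree of $T_X$ that contains the representatives of $C$, and put
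\[
S_C(x)=\sum_{Y}\mathcal E_{T_Y}(x)+\min\big\{\mathcal E_{T'_C}(y):\ y=x\text{ at the representatives of }C\big\}.
\]
The minimum is a Schur complement of a Laplacian, so $S_C$ is the quadratic form of a Laplacian on $C$. After contracting paths through non-representatives of degree two, it can be computed with $O(|C|^3)$ operations. For a heavy singleton put $S_C=0$.

The trees $T_Y$ are disjoint. The representatives below a given edge of $T_X$ are consecutive in the depth-first order, so that edge belongs to at most two of the trees $T'_C$ arising from $X$. The trees $T_X$ of one level are disjoint. Therefore
\begin{equation}\label{eq:sumS}
\sum_CS_C\preceq(1+2J)L .
\end{equation}

Let $\partial_C$ be the total weight of the edges leaving $C$. Each such edge leaves a part of level $j-1$, so it has $j(e)\ge j$. Thus $2^j\partial_C\le\lambda(C)\le2k$. For $v\in Y\subset C$, apply Cauchy--Schwarz along the path from $v$ to its representative in $T_Y$, and from there to the root in $T'_C$. This gives $(x_v-x_{r(C)})^2\le(2^{j-1}+2^j)S_C(x)$, and so
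\begin{equation}\label{eq:local}
\partial_C\,(x_v-x_{r(C)})^2\le3k\,S_C(x).
\end{equation}

\emph{The preconditioner.} Let $L_C$ be the Laplacian of the edges inside $C$. Let $L_0$ be the Laplacian obtained by moving both endpoints of every edge between clusters to the corresponding roots. The inequality $(a+b+c)^2\le3(a^2+b^2+c^2)$ and \eqref{eq:local} give
\begin{equation}\label{eq:compare}
L\preceq\sum_CL_C+3L_0+9k\sum_CS_C,\qquad L_0\preceq3L+9k\sum_CS_C .
\end{equation}
By (F3), compute a Laplacian $H_0$ on the roots with $\tO(m/k)$ edges and $6L_0\preceq H_0\preceq12L_0$. Put
\[
H_C=2L_C+288k\,S_C .
\]
Comparing diagonal entries gives $D_C\le12\partial_C$, so \eqref{eq:local} implies \eqref{eq:stiff}. The first inequality in \eqref{eq:compare} gives $2L\preceq H$. The second, together with \eqref{eq:sumS}, gives $H\preceq O(kJ)L$. The total cost is $\tO(m+\sum_C|C|^3)=\tO(mk^2)$. \qed

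\section{Reduction to quadratic couplings}\label{app:couplings}

\subsection{Proof of Lemma \ref{lem:poisson}}\label{app:poisson}

For $0\le j<J$ and $s,\zeta\in\R^d$, put
\[
a_j(s,\zeta)=\frac{r(s+\sqrt{t_j}\,\zeta)+r(s-\sqrt{t_j}\,\zeta)}2-r(s)+\frac{Bt_j}2\|\zeta\|_2^2 .
\]
Since $\nabla r$ is $B$-Lipschitz, $0\le a_j(s,\zeta)\le Bt_j\|\zeta\|_2^2$. Averaging over $\zeta\sim\cN(0,\ide)$ gives
\[
a_j(s)=P_{t_j}r(s)-r(s)+Bdt_j/2\in[0,Bdt_j].
\]
Let $K_z$ be the law of the Poisson process of pairs $(j,s)$ with intensity $\lambda_z(j,\rd s)=a_j(s)\,\cN(z,t_j\ide)(\rd s)$. Its total mass telescopes:
\[
M(z)=\sum_{j<J}\Big(P_{2t_j}r(z)-P_{t_j}r(z)+\frac{Bdt_j}2\Big)=-\tilde r(z)+\text{constant}.
\]
The likelihood of a configuration is $e^{-M(z)}$ times the product of the intensities at its points. This proves (a).

For (b), let $\Delta=z'-z$. Then $\log(\rd\lambda_z/\rd\lambda_{z'})=(\|\Delta\|_2^2-2\Delta^T(s-z))/(2t_j)$ and $\nabla M(z)=\int t_j^{-1}(s-z)\,\rd\lambda_z$. The formula for the divergence between Poisson processes gives
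\begin{align*}
\KL(K_z\|K_{z'})&=\int\log\frac{\rd\lambda_z}{\rd\lambda_{z'}}\,\rd\lambda_z+M(z')-M(z)\\
&=\frac{\|\Delta\|_2^2}2\int\frac{\rd\lambda_z}{t_j}+\big[M(z')-M(z)-\nabla M(z)^T\Delta\big].
\end{align*}
The last integral is at most $JBd$. The bracket is at most $B\|\Delta\|_2^2$, because $\nabla\tilde r$ is $2B$-Lipschitz.

For (c), make a Poisson number of proposals with mean $Bdt_j$ for each $j$. A proposal consists of $s\sim\cN(z,t_j\ide)$ and an independent $\zeta$ with density $\|\zeta\|_2^2/d$ with respect to $\cN(0,\ide)$. Such a $\zeta$ has uniform direction and a $\chi^2_{d+2}$ squared norm. Keep $(j,s)$ with probability $a_j(s,\zeta)/(Bt_j\|\zeta\|_2^2)$. The retained points have intensity $\lambda_z$, and $\sum_{j<J}Bdt_j\le Bdt_J$. \qed

\subsection{Proof of Lemma \ref{lem:center}}\label{app:center}

By \eqref{eq:liprc}, the potential of $\nu^y_{\bar x}$ is $3A$-convex. By \eqref{eq:liprc} and Cauchy--Schwarz, the potentials of $\nu^y_{\bar x}$ and $\nu^y_{\hat x}$ differ by a function that is $\|\bar x-\hat x\|_A$-Lipschitz for $\|\cdot\|_A$. Lemma \ref{lem:perturb}(a), applied with $3A$, couples the two laws within $\|\cdot\|_A$-distance $\|\bar x-\hat x\|_A/3$. The transition operator $P$ of the chain therefore divides Lipschitz constants by $3$.

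Let $D=N^{O(1)}$ be at least $1$ and at least the $\|\cdot\|_A$-diameter of $\Omega$, and take $T=\lceil\log_3D\rceil$. Let $G$ be a coordinate of $\sqrt{B_e}\,z_e$, which is $1$-Lipschitz. Then
\[
|\E G(x^{T+1})-\E G(x^T)|=|\E P^TG(x^1)-P^TG(x^0)|\le3^{-T}D\le1 .
\]
For every $k$ we also have the martingale decomposition
\[
G(x^k)-\E G(x^k)=\sum_{i=1}^k\big[P^{k-i}G(x^i)-P^{k-i+1}G(x^{i-1})\big].
\]
By Lemma \ref{lem:perturb}(b), the $i$-th increment is conditionally sub-Gaussian with variance proxy $9^{i-k}/3$. These proxies sum to less than $1$. Hence $|G(x^{T+1})-G(x^T)|\le\Lambda/2$ for all terms $e$ and all coordinates, except with probability at most $\gamma^2$, where $\gamma$ is negligible.

For $t>0$, define the random convex set
\[
\Omega_t=\{x\in\Omega:\ \|z_e(x)-z_e(x^T)\|_2\le t\rho_e\text{ for all }e\}.
\]
We have shown that $x^{T+1}\in\Omega_{1/2}$ with probability at least $1-\gamma^2$. By Markov's inequality, with probability at least $1-\gamma$ the point $x^T$ satisfies $\nu^y_{x^T}(\Omega_{1/2})\ge1-\gamma$. Fix such an $x^T$. The densities of $\pi^y$ and $\nu^y_{x^T}$ are proportional on $\Omega_1$, so
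\[
\pi^y(\Omega_{1/2})\ge(1-\gamma)\,\pi^y(\Omega_1).
\]

The set $\{(x,t):x\in\Omega_t\}$ is convex and $\pi^y$ is log-concave. By Pr\'ekopa's theorem, $t\mapsto\log\pi^y(\Omega_t)$ is concave. Its slope for $t\ge1$ is therefore at most $-2\log(1-\gamma)$. Since $\Omega_D=\Omega$, we obtain
\[
\pi^y(\Omega_1)\ge(1-\gamma)^{2D}\ge1-2D\gamma .
\]
The two laws agree conditionally on $\Omega_1$, so $\TV(\nu^y_{x^T},\pi^y)\le(2D+1)\gamma$. Averaging over $x^T$, the law of $x^{T+1}$ is within $(2D+2)\gamma$ of $\pi^y$. This is negligible, because $D$ does not depend on $\Lambda$. \qed

\end{document}
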